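\documentclass[journal,onecolumn]{IEEEtran}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\def\be{\begin{equation}}
\def\en{\end{equation}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\ep{\varepsilon}

\begin{document}

\title{Additive energy and R\'enyi entropy of regular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best exponent $\beta$ in the bound
$\mathcal E(\mu,\ep)\leq K\ep^{\delta+\beta}$ for the additive energy of
Ahlfors--David regular measures in $\R^d$, of non-integer dimension $\delta$
and with regularity constant $C$, is shown to be asymptotic to
$\frac{\theta(1-\theta)}{4\log C}\log\frac{27}{16}$ as $C\to\infty$, where
$\theta$ is the fractional part of $\delta$. A corresponding formula is
obtained for the R\'enyi entropy of every order $r>1$.
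\end{abstract}

\section{Introduction}\label{s1}

Given a finite measure $\mu$ on $\R^d$ and a scale $\ep>0$, define the
discretization and the additive energy
\begin{align*}
\mu_\ep(x)&=\mu\big(\ep x+[0,\ep)^d\big),\qquad x\in\Z^d,\\
\mathcal E(\mu,\ep)&=\mu^{\otimes4}\big\{|x_1+x_2-x_3-x_4|\leq\ep\big\}.
\end{align*}
We use the maximum norm on $\R^d$, with closed balls $B(x,\rho)$. A non-zero
measure $\mu$ supported in $[0,1]^d$ is called $(\delta,C)$-regular down to
the scale $\ep$ if, for all $\ep\leq\rho\leq1$,
\be\label{reg}
\mu(B(x,\rho))\leq C\rho^\delta\quad(x\in\R^d),\qquad
\mu(B(x,\rho))\geq C^{-1}\rho^\delta\quad(x\in{\rm supp}\,\mu).
\en
Such a measure has total mass between $C^{-1}$ and $C$, and satisfies
$\mathcal E(\mu,\ep)\leq C^4\ep^\delta$. For integer $\delta$ this order is
attained by the Lebesgue measure on a face of the cube. In their work on
spectral gaps of hyperbolic manifolds, Dyatlov and Zahl \cite{D-Z} discovered
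that, for $d=1$ and $0<\delta<1$, one has
\be\label{energy}
\mathcal E(\mu,\ep)\leq K\ep^{\delta+\beta}
\en
with some $\beta>0$ and $K$ depending only on $\delta$ and $C$.

The size of $\beta$ matters, since it enters the exponent in the fractal
uncertainty principle and the width of the resulting spectral gap
(cf. \cite{Dy}). For fixed $\delta$, the value found in \cite{D-Z} has the
form $\exp\{-O(\log^{O(1)}C)\}$. Cladek and Tao \cite{C-T} improved it to
$c\min\{\delta,1-\delta\}\,C^{-25}$, and extended \eqref{energy} to non-integer
$\delta$ in every dimension, with a weaker dependence on $C$. On the other
hand, Cantor sets whose digits fill a long interval show that $\beta$ cannot
exceed a multiple of $1/\log C$ (cf. \cite{D-Z}). To our knowledge, it has
remained open where in this exponentially wide range the truth lies.

The question may be posed in terms of entropy. For a bounded random vector $X$
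with law $\nu$, the R\'enyi entropy of order $r>1$ at the scale $\ep$ is
$$
H_r(X;\ep)=-r'\log\|\nu_\ep\|_r,\qquad r'=\frac{r}{r-1}.
$$
If $X,X'$ are independent with law proportional to $\mu$, then
$\mathcal E(\mu,\ep)$ is comparable to $\exp\{-H_2(X+X';\ep)\}$. So, let
$\beta_r(\delta,C)$ denote the supremum of all $\beta$ such that
\be\label{def}
H_r(X+X';\ep)\geq(\delta+\beta)\log\frac1\ep-K
\en
whenever $\mu$ is $(\delta,C)$-regular down to the scale $\ep\leq 1$, with $K$
independent of $\mu$ and $\ep$. Thus $\beta_2$ is the optimal exponent in
\eqref{energy}. Flattening of this kind, for more general measures and without
sharp exponents, was obtained by Rossi and Shmerkin \cite{Ro-S}.

For densities in $\R^n$, the gain of R\'enyi entropy under convolution is
governed by entropy power inequalities. Bobkov and Marsiglietti \cite{B-M},
following Lieb \cite{L}, derive them from Young's inequality with the best
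constant and the monotonicity of the R\'enyi entropy in its order. In
particular, the sum of two independent vectors with equal entropies of order
$r$ gains at least $\frac n2\log A_r$, where
$$
A_r=4^{-\frac1{r-1}}\,(r+1)^{\frac{r+1}{r-1}}\,r^{-\frac r{r-1}}
$$
(\cite[Proposition 2]{B-M}, cf. also \cite{R-S}). Here we show that the same
constant answers the question about regular measures.

\begin{thm}\label{main}
Let $r>1$, and let $\delta\in(0,d)$ have fractional part $\theta\neq0$. Then,
as $C\to\infty$,
\be\label{eq:main}
\beta_r(\delta,C)=(1+o(1))\,\frac{\theta(1-\theta)}{4\log C}\,\log A_r.
\en
In particular, the optimal exponent in \eqref{energy} is asymptotic to
$\frac{\theta(1-\theta)}{4\log C}\log\frac{27}{16}$.
\end{thm}

Since $\beta_r$ is non-increasing in $C$, it follows that
$\beta_r(\delta,C)\geq c/\log(2C)$ for all $C\geq1$, with $c=c(d,\delta,r)>0$.
Replacing the maximum norm by another norm changes $C$ by a bounded factor and
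does not affect \eqref{eq:main}. We do not obtain a rate for the term $o(1)$.

The constant $\sqrt{27/16}=3\sqrt3/4$ also governs the additive energy of
subsets of the cubes $\{0,\dots,L-1\}^n$ for large $L$. This was conjectured by
Shao \cite{Sh2} and recently proved by Shao and Sun \cite{S-S}. There the
product structure is given in advance. A regular measure has no such structure,
and the number of its ``coordinates'' has to be read off from \eqref{reg}.

Our proof follows the scheme of \cite{B-M}, once Young's inequality is
available for regular measures with the best constant of a suitable dimension.
That inequality is stated in the next section, and proved in
Sections \ref{s3}--\ref{s5}, beginning with functions on a box. As in
\cite{D-Z} and \cite{C-T}, we combine induction on scales with Freiman's
theorem. The new points are that a step of the induction loses a factor
independent of $C$, and that a progression of rank less than $m$ can imitate a
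regular measure only over a precisely known range of scales. Section \ref{s6}
contains the matching examples. In Section \ref{s7} we deduce an entropy power
inequality for dimensions and a fractal uncertainty principle.

\section{Young's inequality at a small scale}\label{s2}

Fix $p,q,r\in(1,\infty)$ with $\frac1{p'}+\frac1{q'}=\frac1{r'}$, that is,
$\frac1p+\frac1q=1+\frac1r$. By the theorem of Beckner \cite{B} and of Brascamp
and Lieb \cite{B-L}, functions on $\R^n$ satisfy
\be\label{young}
\|f*g\|_r\leq\kappa^n\|f\|_p\|g\|_q,\qquad
\kappa=\Big(\frac{c_pc_q}{c_r}\Big)^{1/2}<1,\qquad
c_p=\frac{p^{1/p}}{(p')^{1/p'}}.
\en
If $p=q=\frac{2r}{r+1}$, there is equality when $f=g$ is Gaussian, and
$\kappa^{-2r'}=A_r$.

On $\Z^d$, all functions below are non-negative and finitely supported, and
norms refer to the counting measure. There the classical Young inequality holds
with constant 1. Fix $s>0$ such that $\frac1p\pm s$ and $\frac1q\pm s$ lie in
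$(0,1)$. Then, for finite sets $S,T\subset\Z^d$,
\be\label{off}
\|1_S*1_T\|_r\leq|S|^{\frac1p+t}\,|T|^{\frac1q-t},\qquad t\in\{-s,0,s\}.
\en

Put
$$
\ell=\frac{2\log C}{\theta(1-\theta)},\qquad n=\frac1\ell\,\log\frac1\ep.
$$
Our main estimate says that a regular measure, viewed at the scale $\ep$,
obeys \eqref{young} in a dimension close to $n$. The second factor is
arbitrary.

\begin{prop}\label{multi}
Given $\eta\in(0,1)$, there is $C_0=C_0(\eta,d,\delta,p,q,r)$ with the
following property. If $C\geq C_0$ and $\mu$ is $(\delta,C)$-regular down to
the scale $\ep\leq1$, then for every $g$ on $\Z^d$,
\be\label{eq:multi}
\|\mu_\ep^{1/p}*g\|_r\leq K\kappa^{(1-\eta)n}\,\|g\|_q,
\en
where $K$ does not depend on $\mu$, $\ep$ and $g$.
\end{prop}

Let us translate this into entropies. Suppose that the law of $X$ is
proportional to $\mu$, and that $Y$ is bounded, independent of $X$, and has law
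$\nu$. By \eqref{reg}, $\mu_\ep\leq(C\ep^\delta)^{1/p'}\mu_\ep^{1/p}$. Also,
$(\mu*\nu)_\ep$ is bounded by the sum of $2^d$ translates of $\mu_\ep*\nu_\ep$.
Apply \eqref{eq:multi} with $g=\nu_\ep$. Since $q<r$, we have
$H_q(Y;\ep)\geq H_r(Y;\ep)$, and we arrive at a relation which involves the
order $r$ only:
\be\label{entropic}
\frac1{r'}\,H_r(X+Y;\ep)\geq\frac{\delta}{p'}\log\frac1\ep+
\frac1{q'}\,H_r(Y;\ep)+(1-\eta)\,n\log\frac1\kappa-K.
\en
Here $K$ denotes another constant of the same kind.

Now take $Y=X'$ and $p=q=\frac{2r}{r+1}$. The bound $\mu_\ep\leq C\ep^\delta$
gives $H_r(X';\ep)\geq\delta\log\frac1\ep-2\log C$, so \eqref{entropic} yields
$$
\beta_r(\delta,C)\geq(1-\eta)\,\frac{\log A_r}{2\ell}\qquad(C\geq C_0).
$$
This is the lower bound in Theorem \ref{main}.

\section{The case of a box}\label{s3}

We first transfer \eqref{young} to lattices. This section and the next one
adapt known arguments, and are included in order to have the precise statements
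that we need.

\begin{lemma}\label{line}
For functions $F,G$ on $\Z$,
$$
\|F*G\|_r\leq\kappa\,\|F\|_p\|G\|_q+\tfrac14\,\|F\|_\infty\|G\|_\infty.
$$
\end{lemma}

\begin{proof}
Let $S,T,U\subset\Z$ have cardinalities $a,b,c\geq1$. Pollard's theorem
\cite{P}, applied modulo a large prime, states that
$\sum_x\min\{1_S*1_T(x),t\}\geq t(a+b-t)$ for integers
$0\leq t\leq\min\{a,b\}$. Since $\sum_x1_S*1_T(x)=ab$, for such $t$ we get
$$
\sum_{x\in U}1_S*1_T(x)\leq\psi(t),\qquad\psi(t)=tc+(a-t)(b-t).
$$
On the real line, the function $\tau=1_{[-a/2,a/2]}*1_{[-b/2,b/2]}$ satisfies
$\int(\tau-t)_+=(a-t)(b-t)$ for $0\leq t\leq\min\{a,b\}$. Hence
$\int_{-c/2}^{c/2}\tau=\psi(t_0)$ with $t_0=\tau(c/2)$. As $\psi$ is a monic
quadratic polynomial, its minimum over the integers in $[0,\min\{a,b\}]$
exceeds its minimum over this interval by at most $\frac14$. Therefore
$$
\sum_{x\in U}1_S*1_T(x)\leq\int_{-c/2}^{c/2}\tau+\frac14.
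$$
Apply this to the level sets of $F$, $G$ and a third function $H$, and integrate
over the levels. If $F^*$ is the symmetric decreasing function on $\R$
equimeasurable with $F$, and similarly for $G$ and $H$, we obtain
$$
\sum_xH(x)\,F*G(x)\leq\int_\R H^*\,(F^**G^*)+
\tfrac14\,\|F\|_\infty\|G\|_\infty\|H\|_\infty.
$$
It remains to use \eqref{young} and to take the supremum over $H$ with
$\|H\|_{r'}=1$, for which $\|H\|_\infty\leq1$.
\end{proof}

\begin{lemma}\label{box}
Let $f,g$ take values in $[0,1]$ and be supported in the box
$\prod_{i=1}^k\{0,\dots,L_i-1\}$, of cardinality $\Pi$. For $0\leq m\leq k$,
$$
\|f*g\|_r\leq\kappa^m\|f\|_p\|g\|_q+
\frac14\sum_{i=1}^m\Big(\frac{\Pi}{L_i}\Big)^{1+\frac1r}.
$$
\end{lemma}

\begin{proof}
We use induction on $m$, slicing as in \cite{B}. The case $m=0$ is the
classical Young inequality. For $m\geq1$, let $f_a$ and $g_b$ be the slices on
which the $m$-th coordinate equals $a$ and $b$, and put $F(a)=\|f_a\|_p$,
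$G(b)=\|g_b\|_q$, $I=\{0,\dots,L_m-1\}$. By the induction hypothesis,
$$
\|(f*g)_c\|_r\leq\sum_{a+b=c}\|f_a*g_b\|_r\leq
\kappa^{m-1}F*G(c)+
\frac{1_I*1_I(c)}4\sum_{i<m}\Big(\frac{\Pi}{L_iL_m}\Big)^{1+\frac1r}.
$$
Take the $\ell^r$-norm in $c$, and use Lemma \ref{line} together with
$\|1_I*1_I\|_r\leq L_m^{1+1/r}$ and
$\|F\|_\infty\|G\|_\infty\leq(\Pi/L_m)^{1+1/r}$.
\end{proof}

\section{The case of finite sets}\label{s4}

A progression of rank $k\geq0$ in $\Z^d$ is a set
\be\label{prog}
P=\{x_0+\pi z:\ z\in\Z^k,\ 0\leq z_i<L_i\},
\en
where $\pi:\Z^k\to\Z^d$ is linear and the sides $L_i$ are positive integers.
It is proper if $\pi$ is injective on this box, and 2-proper if $\pi$ is
injective on the sum of the box with itself. For finite sets, write
$$
E(S,T)=\|1_S*1_T\|_2^2=\sum_x|S\cap(x+T)|^2,\qquad E(S)=E(S,S),
$$
so that $E(S,T)^2\leq E(S)E(T)$. We use three classical results
(cf. \cite{T-V}, and \cite{Bi} for the 2-proper form of the last one).

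\begin{itemize}
\item Ruzsa's triangle inequality: $|Z|\,|S-T|\leq|S-Z|\,|Z-T|$.
\item The Balog--Szemer\'edi--Gowers theorem: if $E(U)\geq\xi|U|^3$, then some
$U'\subset U$ satisfies $|U'|\geq c|U|$ and $|U'-U'|\leq K|U|$, where $c>0$ and
$K$ depend only on $\xi$.
\item Freiman's theorem: if $V\subset\Z^d$ and $|V-V|\leq K|V|$, then $V$ lies in
a 2-proper progression $P$ such that the rank of $P$ and $|P|/|V|$ are bounded
in terms of $K$.
\end{itemize}

The next statement is a bilinear version of a theorem of Shao \cite{Sh1} on
sets with large additive energy.

\begin{prop}\label{inverse}
Given $m\geq1$, there is $c=c(m,d,p,q,r)>0$ such that, whenever finite sets
$S,T\subset\Z^d$ satisfy
\be\label{large}
\|1_S*1_T\|_r>2\kappa^m|S|^{1/p}|T|^{1/q},
\en
some proper progression $P$ of rank at most $m-1$ satisfies
$|S\cap P|\geq c\max\{|S|,|P|\}$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of pairs $(S,T)$ satisfying \eqref{large} along
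which
\be\label{none}
\sup_P\frac{|S\cap P|}{\max\{|S|,|P|\}}\to0,
\en
where $P$ runs over proper progressions of rank at most $m-1$. Asymptotic
notation refers to this sequence, and we pass to subsequences freely. Taking a
single point for $P$, we see that $M=|S|\to\infty$. By \eqref{off} and
\eqref{large}, $|T|$ is comparable to $M$. Hence $|S|^{1/p}|T|^{1/q}$ is
comparable to $M^{1+1/r}$.

Put $U=S\cup T$. For $S',T'\subset U$, the function $1_{S'}*1_{T'}$ has sum
$O(M^2)$ and maximum $O(M)$. H\"older's inequality then gives
\be\label{interp}
\|1_{S'}*1_{T'}\|_r=O(M^{1+1/r})\,\big(E(S',T')/M^3\big)^a,\qquad
a=\min\{1/r,1/r'\}.
\en
Fix a small $\xi>0$. As long as the remaining part of $U$ has energy greater
than $\xi M^3$, remove from it a subset given by the
Balog--Szemer\'edi--Gowers theorem. This produces a partition
$U=U_0\cup U_1\cup\dots\cup U_J$, with $J$ bounded and so without loss of
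generality constant, such that $E(U_0)\leq\xi M^3$, while for $i\geq1$ the sizes
$|U_i|$ and $|U_i-U_i|$ are comparable to $M$. By \eqref{interp},
$\|1_{U_0}*1_U\|_r=O(\xi^{a/2}M^{1+1/r})$ with an implied constant independent
of $\xi$. We choose $\xi$ so that
\be\label{rest}
2\,\|1_{U_0}*1_U\|_r\leq\tfrac12\,\kappa^m|S|^{1/p}|T|^{1/q}.
\en

We may assume that, for all $i,j\geq1$, the ratio
$\max_x|U_i\cap(x+U_j)|/M$ converges. If its limit is zero, then
$E(U_i,U_j)=o(M^3)$, and $\|1_{U_i}*1_{U_j}\|_r=o(M^{1+1/r})$ by
\eqref{interp}. If the limit is positive, join $i$ and $j$ by an edge. In this
case Ruzsa's inequality, with $Z$ the largest intersection, gives
$|U_i-U_j|=O(M)$. Using it again with $Z$ one of the sets $U_i$, we get the same
bound for all $i,j$ in one connected component of this graph. Let $V$ run over
the unions of the $U_i$ along the components. Then $|V-V|=O(|V|)$, and
\be\label{split}
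\|1_S*1_T\|_r\leq2\,\|1_{U_0}*1_U\|_r+
\sum_V\|1_{S\cap V}*1_{T\cap V}\|_r+o(M^{1+1/r}).
\en

By Freiman's theorem, $V$ lies in a 2-proper progression of bounded rank and of
size $O(M)$. We may assume that the rank is constant, and that each side is
either bounded or tends to infinity. If at least $m$ sides tend to infinity, we
pull the sets back to the box. This preserves the norm of the convolution, so
Lemma \ref{box} gives
\be\label{cluster}
\|1_{S\cap V}*1_{T\cap V}\|_r\leq
\kappa^m|S\cap V|^{1/p}|T\cap V|^{1/q}+o(M^{1+1/r}).
\en
In the other case, $V$ is covered by $O(1)$ proper progressions of rank at most
$m-1$ and of size $O(M)$. Then $|S\cap V|=o(M)$ by \eqref{none}, and
\eqref{cluster} follows from the classical Young inequality.

Finally, the sets $V$ are disjoint and $\frac1p+\frac1q\geq1$, so
$\sum_V|S\cap V|^{1/p}|T\cap V|^{1/q}\leq|S|^{1/p}|T|^{1/q}$. Thus
\eqref{rest}--\eqref{cluster} bound $\|1_S*1_T\|_r$ by
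$(\frac32\kappa^m+o(1))\,|S|^{1/p}|T|^{1/q}$, which contradicts \eqref{large}.
\end{proof}

\section{The general case}\label{s5}

We now prove Proposition \ref{multi}. The scales will be grouped into blocks of
logarithmic length about $m\ell$, and each block will contribute essentially
the factor $\kappa^m$, according to the following lemma.

\begin{lemma}\label{block}
Let $m\geq1$, let $C$ be large enough in terms of $m,d,\delta,p,q,r$, and put
$R=\lceil e^{(m+1)\ell}\rceil+1$. Suppose that $\sigma$ is a finite measure on
$\R^d$ such that, for some $\omega>0$, the measure $\sigma/\omega$ satisfies
\eqref{reg} for all $1\leq\rho\leq R$. Let $v$ be the restriction of $\sigma_1$
to $\{-1,\dots,R\}^d$, and let $\Omega=[-R,2R)^d$. Then, for every $g$ on $\Z^d$,
$$
\|v^{1/p}*g\|_r\leq K_1\,m\,\kappa^m\,\sigma(\Omega)^{1/p}\,\|g\|_q,
$$
where $K_1$ depends only on $p,q,r$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{multi}]
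Choose $m$ so large that $6^dK_1m\kappa^m\leq\kappa^{(1-\eta)(m+2)}$. Then take
$C$ so large that Lemma \ref{block} applies and $\log R\leq(m+2)\ell$.

Call $Q_x=R^j\ep\,(x+[0,1)^d)$, $x\in\Z^d$, the cubes of level $j$, and write
$Q^*$ for the cube concentric with $Q$ and three times as wide. Let $\Phi_j$ be
the least constant such that
$$
\big\|(\mu|_Q)_\ep^{1/p}*g\big\|_r\leq\Phi_j\,\mu(Q^*)^{1/p}\,\|g\|_q
$$
for all cubes $Q$ of level $j$ and all $g$. Since $\|g\|_r\leq\|g\|_q$, we have
$\Phi_0\leq1$. We claim that
\be\label{step}
\Phi_{j+1}\leq6^dK_1m\kappa^m\,\Phi_j\qquad\text{if }R^{j+1}\ep\leq1.
\en

Let $Q$ have level $j+1$. After a translation, it is the union of the cubes
$Q_x$ of level $j$ with $x\in\{0,\dots,R-1\}^d$. For these $x$, put
$f_x=(\mu|_{Q_x})_\ep^{1/p}$ and $w(x)=\mu(Q_x^*)^{1/p}$, and let $w=0$
elsewhere. For $y\in\Z^d$, let $g_y$ be the restriction of $g$ to
$R^jy+[0,R^j)^d$, and put $G(y)=\|g_y\|_q$. Then
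$$
(\mu|_Q)_\ep^{1/p}*g=\sum_zF_z,\qquad F_z=\sum_{x+y=z}f_x*g_y,\qquad
\|F_z\|_r\leq\Phi_j\cdot(w*G)(z).
$$
The function $F_z$ is supported in $R^jz+[0,2R^j)^d$, so at most $2^d$ of these
functions are non-zero at any point. Hence
$$
\big\|(\mu|_Q)_\ep^{1/p}*g\big\|_r\leq2^d\,\Phi_j\,\|w*G\|_r.
$$
Let $\sigma$ be the image of $\mu$ under the dilation by $(R^j\ep)^{-1}$. It
satisfies the hypothesis of Lemma \ref{block} with $\omega=(R^j\ep)^\delta$, and
$\sigma(\Omega)=\mu(Q^*)$. Moreover,
$w(x)\leq\sum_{e\in\{-1,0,1\}^d}v(x+e)^{1/p}$ and $\|G\|_q=\|g\|_q$. Thus
\eqref{step} follows from the lemma.

Let $J$ be the largest integer with $R^J\ep\leq1$. Then $(m+2)J\geq n-(m+2)$,
so that $\Phi_J\leq\kappa^{(1-\eta)(n-m-2)}$. Since $[0,1]^d$ is covered by at
most $(R+1)^d$ cubes of level $J$, and $\mu(\R^d)\leq C$, we obtain
\eqref{eq:multi}.
\end{proof}

The proof of Lemma \ref{block} rests on a description of the way in which a
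progression is distributed among the scales.

\begin{lemma}\label{count}
Let $\pi:\R^k\to\R^d$ be linear, let $L_1,\dots,L_k\geq1$, and put
$$
\mathcal B_\rho=\{z\in\R^k:\ |z_i|\leq L_i\text{ for all }i,\ |\pi z|\leq\rho\},
\qquad\mathcal N(\rho)=|\mathcal B_\rho\cap\Z^k|.
$$
Then $\R$ splits into at most $k+1$ intervals, on each of which
$\log\mathcal N(e^t)$ differs from a concave, piecewise linear function with
integer slopes by at most a constant depending only on $k$ and $d$.
\end{lemma}

\begin{proof}
The linear span of $\mathcal B_\rho\cap\Z^k$ increases with $\rho$. It therefore
takes at most $k+1$ values, each on an interval. Consider the interval on which
it equals $W$. If $W=\{0\}$, then $\mathcal N=1$ there. Otherwise, we use the
classical fact that the number of lattice points in a symmetric convex body,
when these points span the space, is comparable to the volume of the body
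divided by the covolume of the lattice, with constants depending only on the
dimension (cf. \cite[Chapter 3]{T-V}). Thus $\mathcal N(\rho)$ is comparable to a
fixed multiple of the volume of $\mathcal B_\rho\cap W$.

This body lies between the ellipsoids $\{\mathcal Q\leq1\}$ and
$\{\mathcal Q\leq k+d\}$ in $W$, where
$$
\mathcal Q(z)=\sum_{i=1}^k\frac{z_i^2}{L_i^2}+
\frac1{\rho^2}\sum_{j=1}^d(\pi z)_j^2.
$$
Diagonalize the second sum with respect to the first one on $W$, and let
$\rho_i^2$ be its non-zero eigenvalues. The volume of $\{\mathcal Q\leq1\}$ is a
fixed multiple of $\prod_i(1+\rho_i^2/\rho^2)^{-1/2}$, which is comparable to
$\prod_i\min\{1,\rho/\rho_i\}$. The logarithm of the last product is a concave,
piecewise linear function of $\log\rho$ with integer slopes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
By homogeneity, assume that $\sigma(\Omega)=\|g\|_q=1$. For $i,j\in\Z$, put
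$$
S_i=\{2^{i-1}<v\leq2^i\},\quad T_j=\{2^{j-1}<g^q\leq2^j\},\quad
a_i=2^i|S_i|,\quad b_j=2^j|T_j|.
$$
Then $\sum a_i\leq2$ and $\sum b_j\leq2$.

\vskip2mm
Step 1: If $a_i>\kappa^{mr}$, then for every finite set $T$,
\be\label{heavy}
\|1_{S_i}*1_T\|_r\leq2\kappa^m|S_i|^{1/p}|T|^{1/q}.
\en
Suppose not. In this step, implied constants depend only on
$m,d,\delta,p,q,r$. Proposition \ref{inverse} provides a proper progression $P$
of rank $k\leq m-1$, written as in \eqref{prog}, such that $S'=S_i\cap P$
satisfies $|S'|\gtrsim|P|$ and $2^i|S'|\gtrsim1$. Let $\mathcal N$ be the
corresponding function from Lemma \ref{count}. Fix an integer
$1\leq\rho\leq R-1$, and consider the tiles $I=\rho\,(x+[0,1)^d)$, $x\in\Z^d$.
A ball of radius $\rho$ meets at most $3^d$ tiles.

For each tile $I$ which meets $P$, choose a point $x_0+\pi z_I\in P\cap I$, with
$z_I$ in the box of \eqref{prog}. The sets $z_I+(\mathcal B_\rho\cap\Z^k)$ lie in
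a box with $3^k|P|$ points, and any $z$ belongs to at most $3^d$ of them, since
the corresponding tiles meet $B(x_0+\pi z,\rho)$. So at most
$3^{k+d}|P|/\mathcal N(\rho)$ tiles meet $P$. One of them must satisfy
$|S'\cap I|\gtrsim\mathcal N(\rho)$, and hence
$$
2^i\mathcal N(\rho)\lesssim\sigma(I)\leq C\omega\rho^\delta.
$$

In the other direction, taking differences shows that a tile contains at most
$\mathcal N(\rho)$ points of $P$. So at least $|S'|/\mathcal N(\rho)$ tiles meet
$S'$. Each of them contains a point of ${\rm supp}\,\sigma\cap[-1,R+1)^d$. The
balls of radius $\rho$ around these points lie in $\Omega$ and overlap at most
$3^d$ times. Therefore
$C^{-1}\omega\rho^\delta\,|S'|/\mathcal N(\rho)\leq3^d$, and
$$
2^i\mathcal N(\rho)\gtrsim C^{-1}\omega\rho^\delta.
$$

As $\mathcal N$ is monotone, both bounds extend to all real $\rho\in[1,R-1]$.
Consequently, the oscillation of $\log\mathcal N(e^t)-\delta t$ on
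$[0,\log(R-1)]$ is at most $2\log C+O(1)$. Split this range into at most $m$
intervals as in Lemma \ref{count}. On each of them our function is, up to
$O(1)$, a concave function all of whose slopes are either at least $1-\theta$
or at most $-\theta$. Such a function first increases and then decreases, so
the length of the interval is at most
$$
\big(2\log C+O(1)\big)\Big(\frac1{1-\theta}+\frac1\theta\Big)=\ell+O(1).
$$
Thus $(m+1)\ell\leq\log(R-1)\leq m\ell+O(1)$, which is false for large $C$. This
proves \eqref{heavy}.

\vskip2mm
Step 2: Summation over the levels. We have
$$
\|v^{1/p}*g\|_r\leq\sum_{h\in\Z}\Sigma_h,\qquad
\Sigma_h=\sum_{i-j=h}2^{\frac ip+\frac jq}\,\|1_{S_i}*1_{T_j}\|_r.
$$
By H\"older's inequality, $\sum_{i-j=h}a_i^xb_j^y\leq4$ whenever $x,y\in(0,1]$
and $x+y\geq1$. According to \eqref{off}, the general term of $\Sigma_h$ is at
most $2^{-th}a_i^{1/p+t}b_j^{1/q-t}$ for $t\in\{-s,0,s\}$. Choosing the sign of
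$t$, we get $\Sigma_h\leq4\cdot2^{-s|h|}$.

On the other hand, if $a_i\leq\kappa^{mr}$, the choice $t=0$ bounds the term by
$\kappa^ma_i^{1/q'}b_j^{1/q}$, since $\frac1p=\frac1r+\frac1{q'}$. If
$a_i>\kappa^{mr}$, it is at most $2\kappa^ma_i^{1/p}b_j^{1/q}$ by \eqref{heavy}.
Hence $\Sigma_h\leq12\kappa^m$, and
$$
\|v^{1/p}*g\|_r\leq\sum_{h\in\Z}\min\{12\kappa^m,\,4\cdot2^{-s|h|}\}
\leq K_1m\kappa^m.\qedhere
$$
\end{proof}

\section{Upper bound on the optimal exponent}\label{s6}

Here we complete the proof of Theorem \ref{main}. Take $p=q=\frac{2r}{r+1}$ and
fix $\eta>0$. The examples are Cantor measures whose digits are drawn, $m$ at a
time, from a set resembling a Euclidean sphere in $\R^m$. For discrete cubes,
lattice balls were proposed in a similar role by Shao \cite{Sh2} and analyzed by
Long \cite{Lo}.

\begin{lemma}\label{digits}
There exist $m\geq1$ and a finite set $D_0\subset\{0,1,2,\dots\}^m$ such that,
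for every integer $L\geq1$, the set $D=LD_0+\{0,\dots,L-1\}^m$ satisfies
\be\label{eq:digits}
\|1_D*1_D\|_r\geq\kappa^{(1+\eta)m}\,|D|^{2/p}.
\en
\end{lemma}

\begin{proof}
The function $\phi(x)=\exp\{-\sum x_i^2\}$ on $\R^m$ gives equality in
\eqref{young}. Let $\chi$ be the multiple of $(\phi*\phi)^{r-1}$ with
$\|\chi\|_{r'}=1$, so that
$\iint\phi(x)\phi(y)\chi(x+y)\,dx\,dy=\kappa^m\|\phi\|_p^2$. Under the
probability density proportional to this integrand, the pairs $(x_i,y_i)$ are
independent, and have a common Gaussian law which is exchangeable and does not
depend on $m$. By Chebyshev's inequality, with probability at least $\frac12$
both $x$ and $y$ lie in a shell
$\Gamma=\{x:|\sum x_i^2-s_0m|\leq K\sqrt m\}$, where $s_0$ and $K$ do not depend
on $m$. Hence, with $|\Gamma|$ the volume of $\Gamma$,
$$
\big(\max_\Gamma\phi\big)^2\,\|1_\Gamma*1_\Gamma\|_r\geq
\tfrac12\,\kappa^m\|\phi\|_p^2\geq
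\tfrac12\,\kappa^m\big(\min_\Gamma\phi\big)^2\,|\Gamma|^{2/p}.
$$
Since $\max_\Gamma\phi\leq e^{2K\sqrt m}\min_\Gamma\phi$, for large $m$ we get
$\|1_\Gamma*1_\Gamma\|_r>\kappa^{(1+\eta)m}|\Gamma|^{2/p}$.

This inequality is invariant under translations and dilations, and it survives
the replacement of $\Gamma$ by a close approximation in measure. It therefore
holds for a set of the form $\Gamma_0=D_0+[0,1)^m$, and then for
$L\Gamma_0=D+[0,1)^m$. Finally,
$$
1_{L\Gamma_0}*1_{L\Gamma_0}=\sum_z(1_D*1_D)(z)\,\Lambda(\cdot-z),\qquad
\Lambda=1_{[0,1)^m}*1_{[0,1)^m}.
$$
Here $\sum_z\Lambda(\cdot-z)=1$ and $\int\Lambda=1$. By Jensen's inequality, the
$L^r$-norm of this function is at most $\|1_D*1_D\|_r$.
\end{proof}

\begin{prop}\label{example}
For all sufficiently large $C$,
$$
\beta_r(\delta,C)\leq(1+2\eta)\,\frac{\log A_r}{2\ell}.
$$
\end{prop}

\begin{proof}
Implied constants may depend on $d,\delta,m,D_0$, but not on $L$, which will be
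large. First let $d=1$, so that $\delta=\theta$. Define $\lambda$ by
$\lambda^{m\theta}=1/|D|$. Then $\lambda^\theta\asymp1/L$, and $L\lambda\to0$ as
$L\to\infty$. Let $\nu$ be the law of
$$
X=\sum_{i\geq1}\xi_i\lambda^i,
$$
where the consecutive blocks of $m$ digits are independent and uniformly
distributed on $D$. The digits are $O(L)$, so
$\sum_{j>i}\xi_j\lambda^j\leq\lambda^i/4$ for all $i\geq0$. Call a piece of
generation $i$ the set of values of $X$ with $i$ prescribed first digits, which
occur with positive probability. Such pieces have diameter at most
$\lambda^i/4$, mutual distances at least $3\lambda^i/4$, and measure
$\asymp\lambda^{i\theta}$.

Let $\rho=u\lambda^i$ with $i\geq1$ and $1<u\leq1/\lambda$. A ball of radius
$\rho$ meets $O(u)$ pieces of generation $i$, and $O(1)$ pieces of generation
$i-1$. If its center lies in the support, it contains at least $\min\{u/2,L\}$
pieces of generation $i$, because the possible values of the $i$-th digit, given
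the previous ones, come in runs of $L$ consecutive integers. Thus
$$
\nu(B(x,\rho))\asymp\rho^\theta\,u^{-\theta}\min\{u,L\}\qquad
(x\in{\rm supp}\,\nu),
$$
and the upper bound holds for every $x$. Since
$1\lesssim u^{-\theta}\min\{u,L\}\leq L^{1-\theta}$, the measure
$\mu=L^{-(1-\theta)/2}\nu$ is regular at all scales, with dimension $\theta$ and
constant $O(L^{(1-\theta)/2})$. Given a large $C$, we can therefore make $\mu$
$(\theta,C)$-regular while
$$
\log L=\frac{2\log C}{1-\theta}+O(1),\qquad\text{that is,}\qquad
\log\frac1\lambda=\ell+O(1).
$$

Now take $\ep=\lambda^{mj}$ with $j\geq1$. The first $j$ blocks of the digitwise
sum of $X$ and $X'$ are independent, and have the law $1_D*1_D/|D|^2$. By
\eqref{eq:digits}, each of them has R\'enyi entropy at most
$\log|D|+\frac12(1+\eta)\,m\log A_r$. These blocks confine $X+X'$ to at most two
cells of length $\ep$. Hence
\begin{align*}
H_r(X+X';\ep)&\leq j\log|D|+\tfrac12(1+\eta)\,mj\log A_r+\log2\\
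&=\Big(\theta+(1+\eta)\,\frac{\log A_r}{2\ell+O(1)}\Big)\log\frac1\ep+\log2.
\end{align*}
Letting $j\to\infty$ in \eqref{def}, we obtain the claim for $d=1$.

In general, take the product of $\mu$ with $\lfloor\delta\rfloor$ copies of the
Lebesgue measure on $[0,1]$, and with point masses at $0$ in the remaining
coordinates. This changes the regularity constant by a bounded factor, and
increases $H_r(X+X';\ep)$ by at most
$\lfloor\delta\rfloor\log\frac1\ep+O(1)$.
\end{proof}

\section{Entropy powers and the fractal uncertainty principle}\label{s7}

The freedom to choose $p$ and $q$ in \eqref{entropic} has not been used so far.
As in \cite{B-M}, it leads to an additive inequality. For a bounded random
vector $Y$, define the lower R\'enyi dimension and the associated power
$$
D_r(Y)=\liminf_{\ep\to0}\frac{H_r(Y;\ep)}{\log(1/\ep)},\qquad
N_r(Y)=\exp\{2\ell D_r(Y)\}.
$$

\begin{cor}
Let $r>1$, $\alpha=\frac{r+1}2$, $0<\eta<\frac12$, and let $C$ be large enough in
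terms of $d,\delta,r,\eta$. If the law of $X$ is proportional to a measure which
is $(\delta,C)$-regular down to every scale, and $Y$ is bounded and independent
of $X$, then
$$
N_r^\alpha(X+Y)\geq(1-\eta)\,\big(N_r^\alpha(X)+N_r^\alpha(Y)\big).
$$
\end{cor}

\begin{proof}
By \eqref{reg}, $D_r(X)=\delta$. Put
$t=N_r^\alpha(X)/(N_r^\alpha(X)+N_r^\alpha(Y))$. If $t\notin[\eta,1-\eta]$, it
is enough to note that $N_r(X+Y)\geq\max\{N_r(X),N_r(Y)\}$. For fixed $p,q$ and
$\eta'>0$, and for large $C$, inequality \eqref{entropic} gives
$$
\frac{N_r^\alpha(X+Y)}{N_r^\alpha(X)+N_r^\alpha(Y)}\geq
\kappa^{-2\alpha r'(1-\eta')}\,t^{r'/p'}(1-t)^{r'/q'}.
$$
By \cite[Lemma 1 and its proof]{B-M}, the right-hand side is at least 1 when
$\eta'=0$, $r'/p'=t$ and $r'/q'=1-t$. By continuity and compactness, one small
$\eta'$ and finitely many pairs $(p,q)$ suffice to make it at least $1-\eta$ for
all $t\in[\eta,1-\eta]$.
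\end{proof}

We finish with the application which motivated \eqref{energy}. Let
$\mathcal F_hf(\xi)=h^{-d/2}\int e^{-2\pi ix\cdot\xi/h}f(x)\,dx$, and let $U$ and
$V$ be the $h$-neighborhoods of the supports of two measures which are
$(\delta,C)$-regular down to the scale $h$. For every
$\beta<\beta_2(\delta,C)$, one has
\be\label{fup}
\|1_U\,\mathcal F_h\,1_V\|_{L^2\to L^2}\leq
Kh^{\frac34(\frac d2-\delta)+\frac\beta4}.
\en
This implication is known (cf. \cite{D-Z}, \cite{Dy}), and we recall the
argument. If $\mu$ is the first measure, then
$1_U\leq Ch^{-\delta}\,\mu*1_{B(0,2h)}$, so \eqref{energy} gives
$\|1_U*1_U\|_2^2\leq Kh^{3(d-\delta)+\beta}$. The same holds for $V$. Let
$\mathcal T$ be the operator in \eqref{fup}. Estimating $\mathcal{TT}^*$ by its
Hilbert--Schmidt norm, and using the Cauchy--Schwarz inequality and Plancherel's
theorem, we get
$$
\|\mathcal T\|^4\leq
h^{-2d}\iint_{U\times U}\Big|\widehat{1_V}\Big(\frac{x-y}h\Big)\Big|^2dx\,dy\leq
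h^{-3d/2}\,\|1_U*1_U\|_2\,\|1_V*1_V\|_2,
$$
and \eqref{fup} follows.

At the critical dimension $\delta=d/2$, with $d$ odd, Theorem \ref{main} thus
yields a fractal uncertainty principle with the exponent
$$
(1-o(1))\,\frac{\log(27/16)}{64\log C}.
$$
For general regular sets on the line, the exponents obtained in \cite{D-J} and
\cite{C-T} decay like a power of $C$. We do not claim that the factor
$\frac1{64}$ is optimal, since the passage from \eqref{energy} to \eqref{fup}
may involve a loss.

\begin{thebibliography}{99}

\bibitem{B} W. Beckner, ``Inequalities in Fourier analysis,''
\emph{Ann. of Math.}, vol. 102, pp. 159--182, 1975.

\bibitem{Bi} Y. Bilu, ``Structure of sets with small sumset,''
\emph{Ast\'erisque}, vol. 258, pp. 77--108, 1999.

\bibitem{B-M} S. G. Bobkov and A. Marsiglietti, ``Variants of the entropy power
inequality,'' \emph{IEEE Trans. Inform. Theory}, vol. 63, pp. 7747--7752, 2017.

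\bibitem{B-L} H. J. Brascamp and E. H. Lieb, ``Best constants in Young's
inequality, its converse, and its generalization to more than three
functions,'' \emph{Adv. Math.}, vol. 20, pp. 151--173, 1976.

\bibitem{C-T} L. Cladek and T. Tao, ``Additive energy of regular measures in one
and higher dimensions, and the fractal uncertainty principle,''
\emph{Ars Inveniendi Analytica}, 2021.

\bibitem{Dy} S. Dyatlov, ``An introduction to fractal uncertainty principle,''
\emph{J. Math. Phys.}, vol. 60, 081505, 2019.

\bibitem{D-J} S. Dyatlov and L. Jin, ``Dolgopyat's method and the fractal
uncertainty principle,'' \emph{Anal. PDE}, vol. 11, pp. 1457--1485, 2018.

\bibitem{D-Z} S. Dyatlov and J. Zahl, ``Spectral gaps, additive energy, and a
fractal uncertainty principle,'' \emph{Geom. Funct. Anal.}, vol. 26,
pp. 1011--1094, 2016.

\bibitem{L} E. H. Lieb, ``Proof of an entropy conjecture of Wehrl,''
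\emph{Comm. Math. Phys.}, vol. 62, pp. 35--41, 1978.

\bibitem{Lo} X. Long, ``Lattice balls with large additive energy in discrete
cubes,'' arXiv:2608.16444, 2026.

\bibitem{P} J. M. Pollard, ``A generalisation of the theorem of Cauchy and
Davenport,'' \emph{J. London Math. Soc. (2)}, vol. 8, pp. 460--462, 1974.

\bibitem{R-S} E. Ram and I. Sason, ``On R\'enyi entropy power inequalities,''
\emph{IEEE Trans. Inform. Theory}, vol. 62, pp. 6800--6815, 2016.

\bibitem{Ro-S} E. Rossi and P. Shmerkin, ``On measures that improve $L^q$
dimension under convolution,'' \emph{Rev. Mat. Iberoam.}, vol. 36,
pp. 2217--2236, 2020.

\bibitem{Sh1} X. Shao, ``Large values of the additive energy in $\R^d$ and
$\Z^d$,'' \emph{Math. Proc. Cambridge Philos. Soc.}, vol. 156, pp. 327--341,
2014.

\bibitem{Sh2} X. Shao, ``Additive energies of subsets of discrete cubes,''
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 2024, doi:10.1017/prm.2024.126.

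\bibitem{S-S} X. Shao and Y.-C. Sun, ``Higher additive energies on discrete
cubes,'' arXiv:2610.07490, 2026.

\bibitem{T-V} T. Tao and V. Vu, \emph{Additive Combinatorics}. Cambridge
University Press, 2006.

\end{thebibliography}

\end{document}
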